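\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Continuation after log-log blow-up]{On continuation after log-log blow-up by vanishing dissipation for $L^2$-critical NLS equations}
\author{Claude}
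\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u(t)$ be a solution of the focusing $L^2$-critical Schr\"odinger equation in dimension one or two, with mass slightly above that of the ground state, which blows up at time $T$ in the log-log regime. No symmetry is assumed. To extend $u(t)$ beyond $T$, we add to the equation a small nonlinear damping or a small viscosity, and let it tend to zero. We prove that the limit exists for all times and is the same in both cases: after $T$, it is the solution issued from the blow-up residue. The two perturbations treat the collapsing mass in opposite ways. Nonlinear damping absorbs none of it in the limit, and ejects it as a ground state profile whose expansion speed tends to infinity, as predicted by Fibich and Klein. Viscosity destroys all of it: the dissipation converges to a Dirac mass at the singularity, whose weight is the mass of the ground state.
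\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Let $d\in\{1,2\}$, $p=2+\frac4d$ and $f(u)=|u|^{4/d}u$. We study the $L^2$-critical nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\Delta u+f(u)=0,\qquad u(0)=u_0\in H^1(\R^d).
\end{equation}
For $d=2$ this is the cubic equation of optical self-focusing. The Cauchy problem is locally well posed in $H^1$ and in $L^2$, solutions are unique in $L^\infty_tH^1_x$, and small $L^2$ data give global solutions in $L^p(\R\times\R^d)$; see \cite{C}. The mass and the energy
$$M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac1p\int|u|^p$$
are conserved. So is the momentum $\int j(u)$, where $j(u)=\Im(\bar u\nabla u)$.

The \emph{ground state} $Q$ is the positive radial $H^1$ solution of $\Delta Q-Q+f(Q)=0$. Weinstein \cite{W1} proved that
\begin{equation}\label{GN}
\phi\in H^1,\quad M(\phi)\le M(Q)\quad\Longrightarrow\quad E(\phi)\ge0,
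\end{equation}
and that $H^1$ solutions with $M(u_0)<M(Q)$ are global.

\subsection{Overview of the blow-up dynamics for $L^2$-critical NLS equations}
At the threshold mass there are the explicit solutions
$$S_\ell(t,x)=\frac1{(\ell t)^{d/2}}Q\Big(\frac x{\ell t}\Big)\exp\Big(\frac{i|x|^2}{4t}-\frac i{\ell^2t}\Big),\qquad t>0,$$
which emerge from a singularity and expand at speed $\ell>0$.

\begin{theorem}[Merle \cite{M3}]\label{TM}
An $H^1$ solution of mass $M(Q)$ which blows up as $t\downarrow0$ is equal to some $S_\ell$, up to a constant phase, a space translation and a Galilean transformation.
\end{theorem}

Slightly above the threshold, blow-up was described by Merle and Rapha\"el.

\begin{theorem}[\cite{MR1,MR2,MR3,MR4,MR5,R}]\label{TMR}
Let $\alpha^*>0$ be small and let
$$\mathcal B_{\alpha^*}=\{u_0\in H^1:\ M(Q)<M(u_0)<M(Q)+\alpha^*\}.$$
The set of $u_0\in\mathcal B_{\alpha^*}$ whose solution blows up at a time $T<+\infty$ with
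\begin{equation}\label{loglog}
\lim_{t\uparrow T}\frac{\|\nabla u(t)\|_{L^2}}{\|\nabla Q\|_{L^2}}\Big(\frac{T-t}{\log|\log(T-t)|}\Big)^{1/2}=\frac1{\sqrt{2\pi}}
\end{equation}
is open in $H^1$, and contains all the data in $\mathcal B_{\alpha^*}$ with negative energy. For such a solution there are $u^*\in L^2$ and parameters $\theta(t)\in\R$, $\lambda(t)\to0$, $x(t)\to x^*\in\R^d$ such that
\begin{equation}\label{residue}
u(t)-\frac{e^{i\theta(t)}}{\lambda(t)^{d/2}}Q\Big(\frac{\cdot-x(t)}{\lambda(t)}\Big)\to u^*\quad\text{in }L^2,\quad\text{as }t\uparrow T.
\end{equation}
\end{theorem}

In particular, $u(t)\rightharpoonup u^*$ in $L^2$ and $M(u^*)=M(u_0)-M(Q)$.

\begin{remark}
Theorem \ref{TMR} relies on the spectral property recalled in Lemma \ref{Lcoer}(2), and so does this paper. That property is proved in \cite{MR1} for $d=1$. For $d=2$, its proof in \cite{FMR} is numerically assisted; see also \cite{YRZ}.
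\end{remark}

\subsection{The $L^2$-critical NLS with a dissipative perturbation}
For $\gamma>0$, consider
\begin{equation}\label{NLSG}\tag{NLS$_\gamma$}
i\partial_tu+\Delta u+f(u)+i\gamma g(u)=0,\qquad u(0)=u_0,
\end{equation}
in one of the following two cases.
\begin{itemize}
\item[\bf(A)] \emph{Nonlinear damping (absorption):} $g(u)=|u|^{q-1}u$ with $q\ge1+\frac4d$.
\item[\bf(V)] \emph{Viscosity (the complex Ginzburg--Landau equation):} $g(u)=-\Delta u+c_0f(u)$ with $c_0\ge0$. In this case we set $q=1+\frac4d$.
\end{itemize}
The solution $u_\gamma$ of \eqref{NLSG} is global for $t\ge0$; see \cite{ACS,Da} and Lemma \ref{Lglob}. It satisfies
\begin{equation}\label{mass}
M(u_\gamma(t))+\int_0^t\!\!\int\mathfrak d_\gamma=M(u_0),\qquad
\mathfrak d_\gamma=\begin{cases}2\gamma|u_\gamma|^{q+1}&\text{in case (A)},\\ 2\gamma\big(|\nabla u_\gamma|^2+c_0|u_\gamma|^p\big)&\text{in case (V)}.\end{cases}
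\end{equation}
The rescaled function $\lambda^{d/2}u_\gamma(\lambda^2t,\lambda x)$ solves the same equation with $\gamma$ replaced by $\gamma\lambda^{-m}$, where
$$m=\frac{d(q-1)}2-2\ge0.$$

\subsection{Main result}
It is an old problem to decide what a solution of \eqref{NLS} becomes after it blows up. The limit of a family of approximations was identified by Merle \cite{M1} for minimal mass blow-up, and by Merle, Rapha\"el and Szeftel \cite{MRS} for the Bourgain--Wang solutions. Both regimes are unstable. For saturated nonlinearities, Merle \cite{M2} obtained compactness and a decomposition of the limit into a singular and a regular part.

For $d\ge4$, Tao \cite{T} defined a unique \emph{semi-Strichartz} continuation, by deleting the concentrated mass and restarting the flow. He suggested that vanishing viscosity might select this continuation for generic data, and left the question open.

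For the stable regime \eqref{loglog}, the results we know of on \eqref{NLSG} beyond time $T$ are formal or numerical. Fibich \cite{F} proposed vanishing nonlinear damping as a way to continue the solution. Fibich and Klein \cite{FK1,FK2} predicted that the core then re-expands at a speed which tends to infinity as $\gamma\to0$, and made the same prediction for viscosity. The amount of mass lost in one collapse is a basic quantity in optical turbulence \cite{DNPZ}. Escorcia and Mailybaev \cite{EM} observed numerically that it tends to zero for $d=1$, and contrasted this with a finite loss expected for $d=2$. See \cite{Ru} for recent numerics on anomalous dissipation by wave collapse.

Three questions arise.
\begin{itemize}
\item {\bf(Convergence)} Does $u_\gamma(t)$ have a limit for $t>T$, and does the limit depend on $g$?
\item {\bf(Core)} What happens to the concentrated bubble?
\item {\bf(Dissipation)} How much mass is lost as $\gamma\to0$?
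\end{itemize}
We answer them for all the solutions of Theorem \ref{TMR}.

\begin{theorem}\label{MT}
Let $d\in\{1,2\}$, let $g$ be as in {\rm(A)} or {\rm(V)}, and let $\alpha^*=\alpha^*(d,g)>0$ be small enough. Let $u_0\in\mathcal B_{\alpha^*}$ be such that the solution $u$ of \eqref{NLS} satisfies \eqref{loglog}. Let $v$ be the global $L^2$ solution of \eqref{NLS} with $v(T)=u^*$, and set
$$u_{\rm ext}(t)=u(t)\ \text{ for }0\le t<T,\qquad u_{\rm ext}(t)=v(t)\ \text{ for }t\ge T.$$
Then, for all $T<T_1<T_0<+\infty$, the following holds as $\gamma\to0$.
\begin{enumerate}
\item $u_\gamma(t)\rightharpoonup u_{\rm ext}(t)$ weakly in $L^2$, uniformly for $t\in[0,T_0]$. The convergence is strong in $\mathcal C([T_1,T_0],L^2_{\rm loc})$. The function $u_{\rm ext}$ solves \eqref{NLS} in the sense of distributions on $(0,+\infty)\times\R^d$.
\item In case {\rm(A)}, we have $\int_0^{\infty}\!\int\mathfrak d_\gamma\to0$. Moreover, there are $T_\gamma\to T$, $x_\gamma\to x^*$, $\theta_\gamma\in\R$ and $\ell_\gamma\to+\infty$ such that
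\begin{equation}\label{eject}
\sup_{t\ge T_1}\big\|u_\gamma(t)-v(t)-e^{i\theta_\gamma}S_{\ell_\gamma}(t-T_\gamma,\cdot-x_\gamma)\big\|_{L^2}\to0,
\end{equation}
and
\begin{equation}\label{speed}
\ell_\gamma=\gamma^{-\frac1m+o(1)}\ \text{ if }m>0,\qquad \log\ell_\gamma=\gamma^{-1+o(1)}\ \text{ if }m=0.
\end{equation}
\item In case {\rm(V)}, we have $u_\gamma\to v$ strongly in $\mathcal C([T_1,T_0],L^2(\R^d))$. For every bounded continuous function $\psi$,
\begin{equation}\label{anomaly}
\int_0^{T_0}\!\!\int\psi\,\mathfrak d_\gamma\,dx\,dt\to M(Q)\,\psi(T,x^*).
\end{equation}
\end{enumerate}
\end{theorem}

\noindent{\it Comments on Theorem \ref{MT}:}

{\it 1. Selection of a continuation.} The limit does not depend on $g$. It is the analogue of Tao's semi-Strichartz solution, so in dimensions one and two the selection suggested in \cite{T} holds on an open set of blow-up data. To our knowledge, the limit of a regularization past a stable blow-up of \eqref{NLS} had not been identified before.

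{\it 2. The fate of the core.} Part (2) proves the infinite speed prediction of \cite{FK1,FK2} for nonlinear damping, and gives the size of the speed. It also shows that the absorbed mass tends to zero for $d=2$ as well as for $d=1$. With viscosity the core is also ejected, but it is then dissipated in a time $o(1)$. This produces the quantized anomalous dissipation \eqref{anomaly}.

{\it 3. Strategy of the proof.} The plan comes from the work of Lan \cite{L} on the saturated critical gKdV equation. One follows the bubble through the singular time by modulation, with the extra parameter $\omega=\gamma/\lambda^m$, shows that it decouples, and identifies the remainder by $L^2$ perturbation theory. For gKdV the bubble leaves by translation to spatial infinity. Here it sits on top of the residue, and we must show that it is destroyed while its scale is still tiny.

To do so, we bound the radiation by a functional $\cF$ whose derivative is, to leading order, $-b$ times the local virial quantity of Merle and Rapha\"el \cite{MR1,MR2}. Related functionals appear in \cite{MR4,RS}. The reversal of the collapse is governed by the reduced system derived formally in \cite{F}. After the reversal, the localized mass is below $M(Q)$. We then control the expansion by a localized virial identity and by \eqref{GN} with a quadratic phase, a device due to Banica \cite{B}.

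{\it 4. Other regimes.} Assumption \eqref{loglog} is not expected to be removable: for minimal mass blow-up, the formal analysis of \cite{FK1,FK2} gives a finite expansion speed. Large masses, higher dimensions and saturated nonlinearities are not treated here.

\subsection{Notation}
We write $(\phi,\psi)=\Re\int\phi\bar\psi$, $\Lambda=\frac d2+y\cdot\nabla$ and $E'(\phi)=-\Delta\phi-f(\phi)$. The real and imaginary parts of $\eps$ are $\eps_1$ and $\eps_2$, and similarly for $\xi$. The relation $a\sim b$ means $a\lesssim b\lesssim a$. The operators
$$L_+=-\Delta+1-\big(1+\tfrac4d\big)Q^{4/d},\qquad L_-=-\Delta+1-Q^{4/d}$$
satisfy $L_+\Lambda Q=-2Q$, $L_-(|y|^2Q)=-4\Lambda Q$ and $L_-(yQ)=-2\nabla Q$. We set
$$k_0=\tfrac14\|yQ\|_{L^2}^2,\qquad D_0=(g(Q),Q)>0,\qquad\|\xi\|_\cH^2=\int|\nabla\xi|^2+\int|\xi|^2e^{-|y|}.$$
Integration along rays and the Sobolev and Gagliardo--Nirenberg inequalities give, for $A\ge1$ and $c>0$,
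\begin{equation}\label{hardy}
\begin{gathered}
\int_{|y|\le A}|\xi|^2\lesssim A^3\|\xi\|_\cH^2,\qquad\|e^{-c|y|}\xi\|_{L^r}\lesssim_{c,r}\|\xi\|_\cH\quad(2\le r<\infty),\\
\int|\xi|^r\lesssim_r\|\xi\|_{H^1}^{r-2}\|\nabla\xi\|_{L^2}^2\quad(p\le r<\infty).
\end{gathered}
\end{equation}
These bounds are used without mention to estimate nonlinear terms.

\section{Modulation analysis for perturbed and unperturbed NLS equations}\label{S2}

\subsection{The Cauchy problem}
Let $U_\gamma(t)=e^{it\Delta}$ and $g_1=g$ in case (A). Let $U_\gamma(t)=e^{(i+\gamma)t\Delta}$ and $g_1=c_0f$ in case (V). Set
$$\cT_\gamma[z_0,h](t)=U_\gamma(t)z_0+i\int_0^tU_\gamma(t-t')h(t')\,dt',$$
so that \eqref{NLSG} reads $u=\cT_\gamma[u_0,f(u)+i\gamma g_1(u)]$. We use the norms
$$\|z\|_{X^0}=\|z\|_{L^\infty_tL^2_x}+\|z\|_{L^p_{t,x}},\qquad\|z\|_{X^1}=\|z\|_{X^0}+\|\nabla z\|_{X^0}.$$
Since $d\le2$, the $X^1$ norm controls the $L^r_{t,x}$ norm for $p\le r<\infty$. Hence
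\begin{equation}\label{g1}
\|g_1(z)\|_{L^{p'}_{t,x}}+\|\nabla g_1(z)\|_{L^{p'}_{t,x}}\lesssim\|z\|_{X^1}^q.
\end{equation}

\begin{lemma}[Linear estimates]\label{Llin}
Uniformly in $\gamma\ge0$, on the time interval $[0,+\infty)$,
$$\|\cT_\gamma[z_0,h]\|_{X^0}\lesssim\|z_0\|_{L^2}+\|h\|_{L^{p'}_{t,x}}.$$
In case {\rm(V)}, fix $(z_0,h)$ and let $\gamma\to0$. Then $\cT_\gamma[z_0,h]\to\cT_0[z_0,h]$ in $L^p_{t,x}$ and in $\mathcal C([0,T_0],L^2)$ for all $T_0$, and $\sup_{t\ge\gamma^{-2}}\|\cT_\gamma[z_0,h](t)\|_{L^2}\to0$.
\end{lemma}

\begin{proof}
The heat semigroup is a contraction on every $L^r$. So $U_\gamma$ and its adjoint satisfy the dispersive and homogeneous Strichartz estimates of $e^{it\Delta}$. The inhomogeneous estimate follows by fractional integration for the $L^p$ norm, and by duality for the $L^\infty L^2$ norm.

For the limits we may assume by density that $h\in C_c^\infty$, and then by Minkowski's inequality that $h=0$. They now follow by dominated convergence, since $e^{t\Delta}$ is strongly continuous on $L^2$ and $L^p$, and tends strongly to $0$ on $L^2$ as $t\to\infty$.
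\end{proof}

The next lemma is standard; compare \cite{ACS,BJ,Da}.

\begin{lemma}\label{Lglob}
We have $u_\gamma\in\mathcal C([0,+\infty),H^1)$. For every $\tau<T$, $u_\gamma\to u$ in $\mathcal C([0,\tau],H^1)$ as $\gamma\to0$.
\end{lemma}

\begin{proof}
By Lemma \ref{Llin} and \eqref{g1}, the Duhamel map is a contraction in $X^1$ on short time intervals, uniformly in $\gamma\in[0,1]$. It converges pointwise as $\gamma\to0$. This gives local existence and the convergence before $T$.

If $m=0$, then \eqref{mass} bounds $u_\gamma$ in $L^p_{t,x}$; in case (V) we also use $\int|u|^p\lesssim M(u)^{2/d}\int|\nabla u|^2$. The $X^1$ norm is then bounded by Lemma \ref{Llin}. If $m>0$, then
\[
\frac d{dt}\int|\nabla u_\gamma|^2\le\int\big(C|u_\gamma|^{4/d}-2\gamma|u_\gamma|^{q-1}\big)|\nabla u_\gamma|^2\le C_\gamma\int|\nabla u_\gamma|^2.\qedhere
\]
\end{proof}

\begin{lemma}[$L^2$ perturbation theory]\label{Lpert}
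Let $z$ solve {\rm(NLS$_\omega$)} on $[0,+\infty)$ and let $\tilde z=\cT_\omega[\tilde z(0),f(\tilde z)+h]$. Assume that $\|z(0)\|_{H^1}+\|\tilde z\|_{X^0}\le M$. If
$$\delta:=\|z(0)-\tilde z(0)\|_{L^2}+\|h\|_{L^{p'}_{t,x}}+\omega$$
is small enough in terms of $M$, then $\|z-\tilde z\|_{X^0}\lesssim_M\delta$ and $\|z\|_{X^1}\lesssim_M1$.
\end{lemma}

\begin{proof}
Split $[0,+\infty)$ into $O_M(1)$ intervals on which $\|\tilde z\|_{L^p}\le\delta_0$, where $\delta_0$ is a small constant. Consider one of them, with left endpoint $a$, and let $N=\|z-\tilde z\|_{X^0}$ there. Lemma \ref{Llin} and \eqref{g1} give
\begin{align*}
N&\lesssim\|z(a)-\tilde z(a)\|_{L^2}+(\delta_0+N)^{4/d}N+\delta\big(1+\|z\|_{X^1}^q\big),\\
\|z\|_{X^1}&\lesssim\|z(a)\|_{H^1}+(\delta_0+N)^{4/d}\|z\|_{X^1}+\delta\|z\|_{X^1}^q.
\end{align*}
We conclude by a continuity argument on each interval in turn.
\end{proof}

\subsection{The nonlinear profile}
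Fix an integer $K\ge20m+30$.

\begin{lemma}\label{Lprof}
There are $b^*(K)>0$ and real radial Schwartz functions $Z_k$ such that
$$Q_b=e^{-ib|y|^2/4}\Big(Q+\sum_{k=1}^Kb^{2k}Z_k\Big),\qquad\Psi_b=E'(Q_b)+Q_b-ib\Lambda Q_b$$
satisfy the following bounds, for $|b|\le b^*(K)$, $|\alpha|\le4$ and $0\le l\le2$:
$$|\partial_y^\alpha\partial_b^lQ_b|\lesssim e^{-|y|/2},\qquad|\partial_y^\alpha\Psi_b|\lesssim b^{2K}e^{-|y|/2}.$$
The implicit constants do not depend on $K$.
\end{lemma}

\begin{proof}
If $Q_b=e^{-ib|y|^2/4}\Sigma$ with $\Sigma$ real, then
$$-e^{ib|y|^2/4}\Psi_b=\Delta\Sigma-\Sigma+\tfrac14b^2|y|^2\Sigma+\Sigma^{1+4/d}.$$
This is a polynomial in $b^2$. The coefficient of $b^{2k}$ vanishes when $L_+Z_k$ equals $\frac14|y|^2Z_{k-1}$ plus a certain polynomial in $Z_0=Q,\dots,Z_{k-1}$. The operator $L_+$ is invertible on radial functions. Its inverse preserves the class of functions whose derivatives are all $O(\langle y\rangle^Ce^{-|y|})$. So we can solve for $Z_1,\dots,Z_K$, and the remainder is $O_K(b^{2K+2})$. Taking $b^*(K)$ small removes the dependence of the constants on $K$.
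\end{proof}

Set $k(b)=(\partial_bQ_b,i\Lambda Q_b)=k_0+O(b)$ and $\Theta(b)=\int_0^bb'k(b')\,db'$. Recall that $E(Q)=0$. Differentiating in $b$, and using $(E'(\phi),\Lambda\phi)=2E(\phi)$, we get
\begin{equation}\label{EQb}
E(Q_b)+\tfrac12\big(M(Q_b)-M(Q)\big)=\Theta(b)+O(b^{2K}),\qquad 2E(Q_b)=(\Psi_b,\Lambda Q_b).
\end{equation}

We recall two coercivity results.

\begin{lemma}\label{Lcoer}
There are $c,C>0$ such that the following holds for all $\xi\in H^1$.
\begin{enumerate}
\item {\rm(Weinstein \cite{W2})} We have $(L_+\xi_1,\xi_1)+(L_-\xi_2,\xi_2)\ge c\|\xi\|_{H^1}^2-C\Pi_1^2$, where
$$\Pi_1=|(\xi_1,Q)|+|(\xi_1,|y|^2Q)|+|(\xi_1,yQ)|+|(\xi_2,\Lambda^2Q)|.$$
\item {\rm(Spectral property \cite{MR1,FMR})} Let $H(\xi)=(\cL_1\xi_1,\xi_1)+(\cL_2\xi_2,\xi_2)$, where
$$\cL_1=-\Delta+\tfrac2d\big(1+\tfrac4d\big)Q^{\frac4d-1}y\cdot\nabla Q,\qquad\cL_2=-\Delta+\tfrac2dQ^{\frac4d-1}y\cdot\nabla Q.$$
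Then $H(\xi)\ge c\|\xi\|_\cH^2-C\Pi_2^2$, where
\begin{align*}
\Pi_2={}&|(\xi_1,Q)|+|(\xi_1,\Lambda Q)|+|(\xi_1,yQ)|\\
&+|(\xi_2,\Lambda Q)|+|(\xi_2,\Lambda^2Q)|+|(\xi_2,\nabla Q)|.
\end{align*}
\end{enumerate}
\end{lemma}

Both are usually stated when the scalar products vanish, and the general form follows by projection. In (1), we use that $L_-\ge0$ has kernel $\R Q$ and that $(Q,\Lambda^2Q)\ne0$.

\subsection{Geometrical decomposition and modulation estimates}
Let $\gamma\ge0$, where $\gamma=0$ corresponds to \eqref{NLS}. We write the solution as
\begin{equation}\label{dec}
\frac{e^{i\theta(t)}}{\lambda(t)^{d/2}}\,w\Big(t,\frac{x-x(t)}{\lambda(t)}\Big),\qquad w=Q_{b(t)}+\eps,
\end{equation}
with the orthogonality conditions of \cite{MR2}:
\begin{equation}\label{orth}
(\eps,|y|^2Q_b)=(\eps,yQ_b)=(\eps,i\Lambda Q_b)=(\eps,i\Lambda^2Q_b)=0.
\end{equation}
At $w=Q$, the Jacobian of these conditions with respect to $(\lambda,x,b,\theta)$ is triangular with nonzero diagonal. Hence $Q+\xi$ has such a decomposition when $\|\xi\|_\cH$ is small. It depends continuously on $\xi$, and
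$$|\lambda-1|+|x|+|\theta|+|b|+\|\eps\|_\cH\lesssim\|\xi\|_\cH.$$
The decomposition persists along the flow, with $C^1$ parameters, while $b$ and $\eps$ stay small.

We introduce the rescaled time $s$ by $ds=\lambda^{-2}dt$, and set
$$\omega=\frac\gamma{\lambda^m},\qquad n=\|\eps\|_\cH,\qquad a_\lambda=\frac{\lambda_s}\lambda+b,\qquad a_\theta=\theta_s-1,\qquad a_x=\frac{x_s}\lambda.$$
Then
\begin{equation}\label{eqw}
\partial_sw=-i\big(E'(w)+w\big)-b\Lambda w+a_\lambda\Lambda w-ia_\theta w+a_x\cdot\nabla w-\omega g(w).
\end{equation}

Let $\chi>0$ be smooth, radial and nonincreasing, with $\chi=1$ for $|y|\le1$ and $\chi=|y|^{-4}$ for $|y|\ge2$. For a radius $A=A(s)$, to be chosen, let $\chi_A=\chi(\cdot/A)$; we allow $\chi_\infty=1$. Define
\begin{gather*}
\cE=E(w),\qquad\mu=\int\chi_A|w|^2-M(Q),\qquad P=\int\chi_A\,j(w),\\
\cN=\int|\nabla\eps|^2+\int\chi_A|\eps|^2,\qquad\nu=b^{2K}+e^{-A/4},\qquad\rho=|\cE|+|P|+\omega+\nu.
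\end{gather*}
By \eqref{hardy}, $n^2\lesssim\cN\lesssim A^3n^2$. In the rest of Section \ref{S2} we assume that
\begin{equation}\label{tube}
\|\eps\|_{H^1}+|b|+\omega+A^{-1}\le\eta_0,\qquad|b|\le b^*(K).
\end{equation}
The small constant $\eta_0$ and the implicit constants depend only on $d$ and $g$.

\begin{proposition}[Modulation estimates]\label{Pmod}
We have $|\cE|+|P|\lesssim n+b^{2K}$ and
\begin{align}
|a_\lambda|&\lesssim(|b|+n)n+\omega+b^{2K},\label{al}\\
|a_x|&\lesssim|P|+(|b|+\cN^{1/2})n+\omega+\nu.\label{ax}
\end{align}
Moreover, the quantity $\cV=k(b)b_s+2\cE+\omega(g(Q_b),i\Lambda Q_b)$ satisfies
\begin{equation}\label{vir}
cn^2-C\rho^2\le\cV\le C(n^2+\rho^2).
\end{equation}
In particular, $|b_s|\lesssim\rho+n^2$.
\end{proposition}

\begin{proof}
\noindent{\bf Step 1. Proof of \eqref{al} and \eqref{ax}.}
Set
$$N(\eps)=f(w)-f(Q_b)-f'(Q_b)\eps,\qquad G(\eps)=\tfrac1p\big(|w|^p-|Q_b|^p\big)-\Re\big(f(Q_b)\bar\eps\big).$$
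Then
\begin{equation}\label{expE}
\cE=E(Q_b)+(E'(Q_b),\eps)+\frac12\int|\nabla\eps|^2-\int G(\eps).
\end{equation}
Using \eqref{EQb}, \eqref{orth} and the oddness of $j(Q_b)$, we obtain
\begin{equation}\label{EP}
\begin{aligned}
\cE&=-(\eps,Q_b)+O(n^2+b^{2K}),\\
P&=-2(\eps_2,\nabla Q)+O\big((|b|+\cN^{1/2}+\nu)n\big).
\end{aligned}
\end{equation}
Let $a=|a_\lambda|+|a_\theta|+|a_x|+|b_s|$. We differentiate \eqref{orth} and use \eqref{eqw}. Up to errors $O((|b|+n)(n+a)+\omega+b^{2K})$, this gives
\begin{equation}\label{sys}
\begin{gathered}
k_0a_\lambda=-(\eps_2,\Lambda Q),\qquad M(Q)a_x=-4(\eps_2,\nabla Q),\qquad k_0b_s=2(\eps_1,Q),\\
\|\Lambda Q\|_{L^2}^2\,a_\theta=(\eps_1,L_+\Lambda^2Q)+O(|b_s|).
\end{gathered}
\end{equation}
Thus $a\lesssim n+\omega+b^{2K}$. Since $(\eps_2,\Lambda Q)=O(|b|n)$, we get \eqref{al}. With \eqref{EP} we get \eqref{ax}, and also $|b_s|+|a_x|\lesssim\rho+\eta_0n$.

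\medskip\noindent{\bf Step 2. Proof of \eqref{vir}.}
This is the local virial computation of \cite{MR1,MR2}, with the dissipation included. Take the scalar product of \eqref{eqw} with $i\Lambda Q_b$. By \eqref{orth}, $(\Lambda w,i\Lambda Q_b)=0$, so
\begin{align*}
b_s\big[k(b)-(\eps,i\Lambda\partial_bQ_b)\big]={}&-(E'(w),\Lambda Q_b)-(1+a_\theta)(\eps,\Lambda Q_b)\\
&+a_x\cdot(\nabla\eps,i\Lambda Q_b)-\omega(g(w),i\Lambda Q_b).
\end{align*}
By scaling, $E''(Q_b)\Lambda Q_b=\Lambda E'(Q_b)+2E'(Q_b)$. By \eqref{orth}, $(\eps,\Lambda E'(Q_b))=(\eps,\Lambda\Psi_b)-(\eps,\Lambda Q_b)$. Together with \eqref{expE}, these identities give
$$(E'(w),\Lambda Q_b)=2\cE-\int|\nabla\eps|^2+2\int G(\eps)-(N(\eps),\Lambda Q_b)+(\eps,\Lambda\Psi_b)-(\eps,\Lambda Q_b).$$
A Taylor expansion shows that
$$\int|\nabla\eps|^2-2\int G(\eps)+(N(\eps),\Lambda Q_b)=H(\eps)+O(\eta_0n^2).$$
Let $\kappa=(\eps_1,\Lambda Q)/\|\Lambda Q\|_{L^2}^2$. Inserting the value of $a_\theta$ from \eqref{sys}, we find
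$$\cV=H(\eps)-\kappa(\eps_1,L_+\Lambda^2Q)+O(\eta_0n^2+\rho n).$$

We have $2\cL_1=L_+\Lambda-\Lambda L_+$. Hence $2\cL_1\Lambda Q=L_+\Lambda^2Q+2\Lambda Q$ and $(\cL_1\Lambda Q,\Lambda Q)=2\|\Lambda Q\|_{L^2}^2$. It follows that
$$H(\eps)-\kappa(\eps_1,L_+\Lambda^2Q)=H(\xi),\qquad\text{where }\xi=\eps-\kappa\Lambda Q.$$
By \eqref{orth} and \eqref{EP}, the function $\xi$ satisfies $\Pi_2\lesssim\rho+\eta_0n$. Also $(\Lambda Q,|y|^2Q)\ne0$ and $(\eps_1,|y|^2Q)=O(|b|n)$, so $\|\xi\|_\cH\sim n$. Now \eqref{vir} follows from Lemma \ref{Lcoer}(2).
\end{proof}

\subsection{Monotonicity formula}
We split the energy into the part $\cG$ carried by the bubble and the part $\cF$ carried by the radiation:
$$\cG=\Theta(b)-\tfrac12\mu,\qquad\cF=\cE-\cG.$$
Let $R=\lambda A$ be the cut-off radius in the original variables, and let $\vartheta=|R_s/R|+A^{-1}$. Let $\cD=0$ in case (A) and $\cD=\|\Delta\eps\|_{L^2}^2$ in case (V). The mass flux is
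\begin{equation}\label{Phi}
\Phi=\int\nabla\chi_A\cdot j(w)-\frac12\int\Big(\frac{R_s}Ry+a_x\Big)\cdot\nabla\chi_A\,|w|^2=O\big(\vartheta(\cN+\nu)\big).
\end{equation}

We shall also use the local momentum identity. Let $Y(s,y)$ be a smooth vector field, bounded together with its derivatives. Then \eqref{eqw} and the bound $\|g(w)\|_{L^2}\lesssim1+\cD^{1/2}$ give
\begin{equation}\label{mom}
\begin{aligned}
\frac d{ds}\int Y\cdot j(w)={}&2\Re\sum_{k,l}\int\partial_kY_l\,\partial_kw\,\partial_l\bar w-\frac12\int\Delta\dive Y\,|w|^2-\frac2{d+2}\int\dive Y\,|w|^p\\
&+\int\Big[\partial_sY+\frac{\lambda_s}\lambda(Y-y\cdot\nabla Y)-a_x\cdot\nabla Y\Big]\cdot j(w)\\
&+O\big(\omega(1+\cD^{1/2})\|Y\|_{W^{1,\infty}}\big).
\end{aligned}
\end{equation}
The mass, momentum and energy identities are justified for $H^1$ solutions by the usual regularization. All the quantities involved are locally absolutely continuous, and differential inequalities are meant almost everywhere.

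\begin{proposition}\label{Pmono}
The following estimates hold.
\begin{enumerate}
\item {\rm(Coercivity)} With $\cF_+=\max(\cF,0)$,
\begin{gather}
c\cN-C(\cE^2+\nu)\le\cF\le C(\cN+\nu),\label{co1}\\
\cN+|\cF|\lesssim\cF_++\cG^2+\nu.\label{co2}
\end{gather}
\item {\rm(Balance laws)}
\begin{align}
|\mu_s+2D_0\omega|&\lesssim\vartheta(\cN+\nu)+\omega(|b|+n+\nu),\label{dmu}\\
\Big|P_s-\frac{\lambda_s}\lambda P\Big|&\lesssim\vartheta(\cN+\nu)+\omega(1+\cD^{1/2}),\label{dP}\\
\cE_s-2\frac{\lambda_s}\lambda\cE+\frac12\omega\cD&\le C\omega,\label{dE}\\
|\cG_s+2b\cE-b\cV|&\lesssim\vartheta(\cN+\nu)+\omega.\label{dG}
\end{align}
\item {\rm(Monotonicity formula)}
\begin{equation}\label{dF}
\cF_s+\tfrac12\omega\cD\le-b\cV+2a_\lambda\cE+\Phi+C\omega(n+\nu).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Expand $\cF=\cE+\frac12\mu-\Theta(b)$ in $\eps$. By \eqref{EQb} and \eqref{orth}, the terms of order zero and one are $O(\nu)$. With $\xi=\chi_A^{1/2}\eps$, we get
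$$2\cF=\int(1-\chi_A)|\nabla\eps|^2+(L_+\xi_1,\xi_1)+(L_-\xi_2,\xi_2)+O(\eta_0\cN+\nu).$$
By \eqref{orth} and \eqref{EP}, $\xi$ satisfies $\Pi_1\lesssim|\cE|+\nu+\eta_0n$. So \eqref{co1} follows from Lemma \ref{Lcoer}(1). Since $\cE^2\le2\cF^2+2\cG^2$ and $|\cF|\lesssim\eta_0$, it implies \eqref{co2}.

(2) and (3). The mass and energy identities read
\begin{equation}\label{ids}
\tfrac12\mu_s=\Phi-\omega(g(w),\chi_Aw),\qquad\cE_s=2\frac{\lambda_s}\lambda\cE-\omega(E'(w),g(w)).
\end{equation}
We have $(g(w),\chi_Aw)=(g(Q_b),Q_b)+O(n+\nu)$, which gives \eqref{dmu}. Then \eqref{dG} follows from $\cG_s=bk(b)b_s-\frac12\mu_s$. Estimate \eqref{dP} is \eqref{mom} with $Y$ equal to $\chi_A$ times a constant vector.

We claim that
\begin{equation}\label{claim}
-(E'(w),g(w))\le-(E'(Q_b),g(Q_b))+Cn-\tfrac12\cD.
\end{equation}
Consider first the power part $g_1$ of $g$. We have
$$-(E'(w),g_1(w))=(f(w),g_1(w))-(g_1'(w)\nabla w,\nabla w).$$
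The real-linear map $g_1'(w)$ is symmetric and nonnegative, so we may drop the term $-(g_1'(w)\nabla\eps,\nabla\eps)$. The other terms differ by $O(n)$ from their values at $\eps=0$. For the viscous part, we have $\|f(w)-f(Q_b)\|_{L^2}\lesssim n$, and thus
$$(E'(w),\Delta w)=-\|\Delta w\|_{L^2}^2-(f(w),\Delta w)=(E'(Q_b),\Delta Q_b)-\cD+O(n+n\cD^{1/2}).$$
This proves \eqref{claim}, and hence \eqref{dE}.

Finally, \eqref{ids} and \eqref{claim} give
\begin{align*}
\cF_s+\tfrac12\omega\cD\le{}&2(a_\lambda-b)\cE-bk(b)b_s-\omega\big(E'(Q_b)+Q_b,g(Q_b)\big)\\
&+\Phi+C\omega(n+\nu).
\end{align*}
Since $E'(Q_b)+Q_b=ib\Lambda Q_b+\Psi_b$, this is \eqref{dF}.
\end{proof}

\section{Asymptotic dynamics near the blow-up time}\label{S3}

From now on $u_0$ is as in Theorem \ref{MT}, and $\alpha^*\le\eta_0^2/4$ is small. Note that $\alpha^*$ does not depend on $K$. We shall define times $t_0<t_1<\dots<t_4$ depending on $\gamma$. We write $s_i$, $\lambda_i$, $b_i$, $x_i$, \dots\ for the values of $s$, $\lambda$, $b$, $x$, \dots\ at $t_i$.

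\begin{proposition}\label{Pdyn}
Every sequence $\gamma\to0$ has a subsequence along which the following holds. There are a constant $\eta_1>0$, times $t_0<t_3<t_4$ and numbers $\ell=\ell(\gamma)>0$ such that $u_\gamma$ has a decomposition \eqref{dec} satisfying \eqref{tube} on $[t_0,t_4]$, with these properties.
\begin{enumerate}
\item We have $t_0<T$, $t_0\to T$, $x_0\to x^*$, $\sup_{[0,t_0]}\|u_\gamma-u\|_{H^1}\to0$, and
\begin{equation}\label{short}
\sup_{[t_0,t_4]}(\lambda+\omega)+\int_{s_0}^{s_4}\lambda^{1/2}\,ds\to0.
\end{equation}
\item We have $\ell\lambda_3\to0$, $\ell\lambda_4=\eta_1$, $\mu_4\le0$ and $A_4\to+\infty$. On $[t_3,t_4]$,
\begin{equation}\label{expand}
\lambda_t\sim\ell,\qquad|x_t|\lesssim\ell^2\lambda,\qquad|b|+n\lesssim\ell\lambda.
\end{equation}
\item If $m>0$, then $\ell=\gamma^{-1/m+o(1)}$. If $m=0$, then $\gamma^{-1+3/K}\lesssim\log\ell\lesssim\gamma^{-1}$.
\end{enumerate}
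\end{proposition}

The log-log law enters the proof only through the choice of $t_0$.

\begin{lemma}\label{Lprep}
There is a sequence of times tending to $T$ along which the decomposition of $u$ satisfies
\begin{equation}\label{prep}
b>0,\qquad b\to0,\qquad x\to x^*,\qquad n<b^K,\qquad\lambda<e^{-1/b}.
\end{equation}
\end{lemma}

\begin{proof}
Rescale $u(t)$ with the parameters of \eqref{residue}, and call the result $Q+\xi$. Then $\xi\to0$ in $L^2_{\rm loc}$, $M(\xi)\to M(u^*)<\alpha^*$ and $E(Q+\xi)\to0$. Expanding the energy gives
$$\|\nabla\xi\|_{L^2}^2\le o(1)+CM(\xi)^{2/d}\|\nabla\xi\|_{L^2}^2,$$
so $\|\xi\|_\cH\to0$. Hence $u$ has a decomposition \eqref{dec} near $T$, with $|b|+n\to0$, $x\to x^*$ and $\lambda\|\nabla u\|_{L^2}\to\|\nabla Q\|_{L^2}$. By \eqref{loglog}, $s\to+\infty$ and
\begin{equation}\label{ls}
\log(1/\lambda)\sim s/\log s.
\end{equation}

We apply Proposition \ref{Pmod} with $\gamma=0$ and $A=\infty$. By the conservation laws, $\cE=O(\lambda^2)$ and $P=O(\lambda)$. So for large $s$,
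\begin{equation}\label{vir0}
k(b)b_s\ge cn^2-\lambda-Cb^{4K},\qquad-\frac{\lambda_s}\lambda\le b+C(b^2+n^2).
\end{equation}
Suppose that $b\le s^{-1/2}$ for all large $s$. Then \eqref{vir0} gives
$$-\frac{\lambda_s}\lambda\le2s^{-1/2}+C'\big(\lambda+k(b)b_s\big).$$
By integration, $\log(1/\lambda)\lesssim s^{1/2}$, which contradicts \eqref{ls}. On the other hand, at a large time where $b=s^{-1/2}$, we have $b_s\ge-Cs^{-2K}>(s^{-1/2})_s$. Therefore $b>s^{-1/2}$ for all large $s$. By \eqref{ls}, we then have $\lambda<e^{-1/b}$.

If $n\ge b^K$ for all large $s$, then \eqref{vir0} gives $b_s>0$. This is impossible, since $b>0$ and $b\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pdyn}]
By Lemmas \ref{Lglob} and \ref{Lprep} and a diagonal argument, we choose $t_0=t_0(\gamma)\uparrow T$ so slowly that:
\begin{itemize}
\item $\sup_{[0,t_0]}\|u_\gamma-u\|_{H^1}\to0$;
\item the decomposition of $u_\gamma(t_0)$ satisfies \eqref{prep};
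\item $\omega_0<b_0^K$ and $\lambda_0\ge\gamma$.
\end{itemize}
By \eqref{mass}, $\|\eps\|_{L^2}^2\le\alpha^*+C(|b|+n)$. So \eqref{tube} holds strictly as long as $|b|+n+\omega+A^{-1}$ is small enough. This will be true in each of the bootstrap arguments below.

\medskip\noindent{\bf Step 1. Differential inequalities during the collapse.}
The collapse has two phases. In each one we choose the radius $A$ and a control function $\varpi$.
\begin{itemize}
\item[(I)] From $s_0$ until the first time $s_1$ at which $\omega=b^K$, we take $A=b^{-2}$ and $\varpi=b^K$.
\item[(II)] From $s_1$ until the first time $s_2$ at which $\omega=\eta b^3$, we freeze $R=R_1=\lambda_1b_1^{-2}$ and take $\varpi=\omega$.
\end{itemize}
Here $\eta$ is a small constant. In both phases, $0<\omega\le\varpi\le\eta b^3$. Let $Z=|\cG|+|P|+\cF$. We assume the bootstrap bounds
\begin{equation}\label{boot}
\cF\le2\varpi,\qquad Z\le C_0\frac\varpi b,\qquad A\ge\frac1b,\qquad\nu\le\frac{\varpi^2}b,
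\end{equation}
together with $b\le b_0^{1/4}$ in (I) and $b\le2b_1$ in (II). In particular $b=o(1)$ as $\gamma\to0$. We fix $C_0$ large first, and then $\eta$ small. In this step, implicit constants depend on neither.

At $s_0$ we have $|\cE|+|P|\lesssim b^K$ and $\cN+|\cF|\lesssim b^{2K-6}$. Hence $\cF=o(\varpi)$ and $Z=o(\varpi/b)$ at that time.

By \eqref{boot}, $|\cG|+|P|\le C_0\varpi/b+|\cF|$. Moreover $(C_0\varpi/b)^2=o(\varpi)$. So \eqref{co2} and Proposition \ref{Pmod} give
\begin{equation}\label{sizes}
\cN+|\cF|+|\cV|\lesssim\varpi,\qquad\rho+|\cG|+|b_s|\lesssim C_0\frac\varpi b,\qquad|a_\lambda|\lesssim b^2.
\end{equation}
Recall that $\mu=2\Theta(b)-2\cG$. If $C_0\eta$ is small, we deduce that
\begin{equation}\label{rates}
-2b\le\frac{\lambda_s}\lambda\le-\frac b2,\qquad|b_s|\le\frac{b^2}{20},\qquad\frac23\le\frac\mu{k_0b^2}\le\frac32.
\end{equation}
Thus $\lambda/b^2$ is decreasing and $\omega$ is nondecreasing. In both phases we get $\vartheta\lesssim b$, $A\ge b^{-2}$ and $\nu\le2^{2K+1}\varpi^2$. This improves the last two bounds in \eqref{boot}. For $r\ge\frac12$, \eqref{rates} also gives $(\lambda^r/b)_s\le-\lambda^r/5$, and so
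\begin{equation}\label{intl}
\int_s^{s'}\lambda^r\le5\,\frac{\lambda^r(s)}{b(s)}\qquad\text{for }s<s'.
\end{equation}

We insert \eqref{al}, \eqref{vir} and \eqref{sizes} into \eqref{dF}. By Young's inequality,
\begin{equation}\label{dF2}
\cF_s+\tfrac12\omega\cD\le-cbn^2+\Phi+CC_0^2\frac{\varpi^2}b.
\end{equation}
The right-hand side is at most $o(\varpi)$. From \eqref{dG} and \eqref{dP},
$$|\cG|_s\le-2b|\cG|+C\varpi,\qquad|P|_s\le-\tfrac b2|P|+C\varpi+\tfrac12\omega\cD.$$
Adding these three inequalities gives $Z_s\le-\frac b2Z+C_1\varpi$, where $C_1$ does not depend on $C_0$ or $\eta$. We take $C_0=8C_1$.

In phase (I), $|\varpi_s/\varpi|\lesssim C_0Kb^{K-2}=o(b)$. In phase (II), $\varpi_s\ge0$. So wherever $Z\ge0$,
$$\Big(\frac{bZ}\varpi\Big)_s\le b\Big(C_1-\frac14\frac{bZ}\varpi\Big).$$
Hence the bound $Z\le\frac12C_0\varpi/b$ propagates through both phases. From now on, constants may depend on $C_0$ and $\eta$.

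\medskip\noindent{\bf Step 2. End of the collapse.}
It remains to improve the bounds on $\cF$ and $b$.

\emph{Phase (I).} By \eqref{rates}, $R_s/R\le-b/4$. Also $|a_x|\le1\ll bA$, and $|y|\ge A$ on the support of $\nabla\chi_A$. Therefore
$$\Phi\le\int|\nabla\chi_A|\Big(|w||\nabla w|-\frac{bA}{16}|w|^2\Big)\le\frac4{bA}\int|\nabla\chi_A||\nabla w|^2\lesssim b^3(n^2+\nu).$$
By \eqref{co1}, $\cF\lesssim b^{-6}n^2+\nu$. So \eqref{dF2} yields
$$\cF_s\le-cb^7\cF+Cb^{2K-1}.$$
Since $\varpi_s/\varpi=o(b^7)$, the ratio $\cF/\varpi$ decreases wherever it is at least $1$. Thus $\cF\le\varpi$.

Next, let $\bar\mu$ be the localized mass $\mu$ computed with the constant radius $R_0=\lambda_0b_0^{-2}$. Since $R\le R_0$, we have $\mu\le\bar\mu$. By \eqref{dmu}, $\bar\mu_s\le C\lambda/R_0$. With \eqref{intl}, this gives $b^2\lesssim\mu\le\bar\mu\lesssim b_0$, which improves the bound $b\le b_0^{1/4}$.

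\emph{Phase (II).} By \eqref{dmu}, $\mu_s\le-D_0\omega$. With \eqref{rates}, this gives $b\le\frac32b_1$ and
$$\int_{s_1}^s\frac\omega b\lesssim\int_{s_1}^s\frac{-\mu_s}{\sqrt\mu}\lesssim b_1.$$
Moreover, $|\Phi|\lesssim\omega/A$, and $\int_{s_1}^sA^{-1}\le5b_1$ by \eqref{intl}. We integrate \eqref{dF2}, using that $\omega$ is nondecreasing:
$$\cF(s)\le\omega_1+Cb_1\omega(s)\le\tfrac32\omega(s).$$

All the bootstrap bounds are now improved. By \eqref{intl} with $r=2$, the time $t$ stays bounded in both phases. Since $u_\gamma$ is global in $H^1$, the scale $\lambda\sim\|\nabla u_\gamma\|_{L^2}^{-1}$ is bounded below for fixed $\gamma$. So $s_1$ and $s_2$ are finite. Set
$$\beta=b_2=o(1).$$

By \eqref{rates}, $|b_s/b|\le\frac1{10}|\lambda_s/\lambda|$. Hence
$$\eta\beta^{3-K}=\frac{\omega_2}{\omega_1}\Big(\frac{b_1}\beta\Big)^K\le\Big(\frac{\lambda_1}{\lambda_2}\Big)^{m+K/10}.$$
Since $K\ge20m+30$, we have $6(m+K/10)\le K-4$. Therefore
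\begin{equation}\label{gap}
\lambda_2\le\beta^6\lambda_1\le\beta^6R_1.
\end{equation}
We keep $R=R_1$ for the rest of the proof, so that $\vartheta=A^{-1}$.

\medskip\noindent{\bf Step 3. Reversal of the collapse.}
Along a subsequence, $\mu_2/(k_0\beta^2)$ converges to some $\mu_*\in[\frac23,\frac32]$. Consider the system
\begin{equation}\label{ODE}
\tilde\lambda'=-\tilde b\tilde\lambda,\qquad\tilde b'=\tilde\mu-\tilde b^2,\qquad\tilde\mu'=-\frac{2D_0\eta}{k_0}\tilde\lambda^{-m},
\end{equation}
in the variable $\sigma$, with $(\tilde\lambda,\tilde b,\tilde\mu)(0)=(1,1,\mu_*)$. While $\tilde b>0$, we have $\tilde\lambda\le1$ and $\tilde b'\le\tilde\mu\le\frac32-c\sigma$. So the solution exists up to a first zero of $\tilde b$, where $\tilde\mu=\tilde b'\le0$. Since $\tilde\mu$ is strictly decreasing, there is a slightly later time $\sigma_*$ at which $\tilde b<0$ and $\tilde\mu<0$. From now on, constants may depend on this solution.

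We regard $(\lambda/\lambda_2,\,b/\beta,\,\mu/(k_0\beta^2))$ as a function of $\sigma=\beta(s-s_2)\in[0,\sigma_*]$. As a bootstrap hypothesis, we assume that it stays in a fixed compact neighborhood, in $(0,\infty)\times\R^2$, of the trajectory of \eqref{ODE}. We also assume $\cF\le\beta^{5/2}$ and $|P|\le\beta^{3/2}$. Then \eqref{gap}, \eqref{co2} and Proposition \ref{Pmod} give
$$\omega\lesssim\beta^3,\qquad A^{-1}\lesssim\beta^6,\qquad\cN+|\cF|+|\cV|\lesssim\cF_++\beta^3,\qquad|\cE|+|a_\lambda|\lesssim\beta^2.$$
So \eqref{dF} becomes
$$\cF_s+\tfrac12\omega\cD\le C\beta(\cF_++\beta^3).$$
At $s_2$ we have $|\cF|\lesssim\beta^3$ and $|P|\lesssim\beta^2$. Gronwall's lemma gives $|\cF|+\int\omega\cD\,ds\lesssim\beta^3$. Then \eqref{dP} gives $|P|\lesssim\beta^2$.

By \eqref{al}, the definition of $\cV$ and \eqref{dmu}, we now have
$$\frac{\lambda_s}\lambda=-b+O(\beta^2),\qquad k_0b_s=\mu-k_0b^2+O(\beta^3),\qquad\mu_s=-2D_0\omega+O(\beta^4),$$
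where $\omega=\eta\beta^3(\lambda/\lambda_2)^{-m}$. In the variable $\sigma$, this is \eqref{ODE} up to errors $O(\beta)$. So the rescaled parameters converge uniformly to the solution of \eqref{ODE}, and the bootstrap closes. At $s_3=s_2+\sigma_*/\beta$ we obtain
\begin{equation}\label{at3}
-b_3\sim\beta,\quad-\mu_3\sim\beta^2,\quad\lambda_3\sim\lambda_2,\quad|\cE_3|+|P_3|\lesssim\beta^2,\quad\omega_3\lesssim\beta^3.
\end{equation}

\medskip\noindent{\bf Step 4. Expansion.}
Set $\ell=-b_3/\lambda_3$ and $\zeta=\ell\lambda$, so that $\zeta_3=-b_3\sim\beta$. Let $\eta_1$ be a small constant; the implicit constants in this step do not depend on it. We follow the solution until the time $s_4$ at which $\zeta=\eta_1$, under the bootstrap bounds
\begin{equation}\label{boot2}
b\le-\zeta/2,\qquad\mu\le0,\qquad\cE\le\zeta^{3/2},\qquad\zeta\ge\zeta_3/2.
\end{equation}
By \eqref{gap} and \eqref{at3}, $A^{-1}\lesssim\beta^5\zeta$ and $\omega\lesssim\beta^3\lesssim\zeta^3$. In particular $\nu\ll b^2$. We have $\cE=\Theta(b)-\frac12\mu+\cF$, and $|\cE|$ is small. So \eqref{co1} gives
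$$b^2+\cN\lesssim\cE.$$
Then $|a_\lambda|\lesssim\zeta^{3/2}$, and hence $\zeta_s\ge\zeta^2/4$. It follows that $\zeta\ge\zeta_3$, and that
\begin{equation}\label{intz}
\int_{s_3}^s\zeta^r\lesssim\beta^{r-1}\ \text{ if }r<1,\qquad\int_{s_3}^s\zeta^r\lesssim\eta_1^{r-1}\ \text{ if }r>1.
\end{equation}

We divide \eqref{dE} by $\zeta^2$ and integrate. This gives $\cE\lesssim\zeta^2$ and $\int\omega\cD\zeta^{-2}\lesssim1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{intD}
\int_{s_3}^s\omega(1+\cD^{1/2})\zeta^{-1}\lesssim\beta.
\end{equation}
Next, \eqref{dmu} gives $\mu\le\mu_3+C\beta^4<0$, and \eqref{dP} gives $|P|\lesssim\beta\zeta$. Thus
\begin{equation}\label{sizes2}
b^2+\cN+\cE+|a_\lambda|+|a_x|\lesssim\zeta^2.
\end{equation}
Only the first bound in \eqref{boot2} remains to be improved.

Let $\varphi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $h(r)=\int_0^r\varphi$ and $L=\zeta^{-1/10}$. Define
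$$Y=L\,h\Big(\frac{|y|}L\Big)\varphi\Big(\frac{|y|}{L^2}\Big)\frac y{|y|},\qquad J=\int Y\cdot j(w),\qquad\phi=\varphi\Big(\frac{2|y|}L\Big)w.$$
The field $Y$ equals $y$ for $|y|\le L$ and vanishes for $|y|\ge2L^2$, and $2L^2\le A$. The matrix $\nabla Y$ is symmetric and bounded, and its eigenvalues are at least $-C/L$. Moreover,
$$|\nabla^3Y|\lesssim L^{-2},\qquad|Y|+|y\cdot\nabla Y|\lesssim L,\qquad|\partial_sY|\lesssim\zeta L.$$
On the annulus $\Omega=\{L/2\le|y|\le2L^2\}$, \eqref{sizes2} gives
$$\int_\Omega\big(|w|^2+|\nabla w|^2\big)\lesssim\zeta^2,\qquad\int_\Omega|w|^p\lesssim\zeta^4.$$
Hence the first line on the right of \eqref{mom} is at least $4E(\phi)-C\zeta^2/L$. In the second line, $\partial_sY$ and $Y-y\cdot\nabla Y$ are supported in $\Omega$, and they contribute $O(L\zeta^3)$. The term with $a_x$ is $O(\zeta^3)$, since $j(Q_b)$ is odd and $\nabla Y$ is even. Therefore
\begin{equation}\label{dJ}
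J_s\ge4E(\phi)-C\zeta^{21/10}-CL\omega(1+\cD^{1/2}).
\end{equation}

We have $\int y\cdot j(Q_b)=-\frac b2\int|y|^2|Q_b|^2$. In $J$ and in $\int y\cdot j(\phi)$, the terms linear in $\eps$ vanish by the condition $(\eps,i\Lambda Q_b)=0$, up to errors exponentially small in $L$. Thus
\begin{equation}\label{Jb}
\begin{gathered}
J=-2k_0b+O(L\zeta^2),\qquad\int y\cdot j(\phi)=-2k_0b+O(L\zeta^2),\\
\int|y|^2|\phi|^2=4k_0+O(\zeta).
\end{gathered}
\end{equation}
Since $M(\phi)\le M(Q)+\mu\le M(Q)$, inequality \eqref{GN} applies to $e^{ib|y|^2/4}\phi$. It gives
$$E(\phi)\ge-\frac b2\int y\cdot j(\phi)-\frac{b^2}8\int|y|^2|\phi|^2\ge\frac12k_0b^2-CL\zeta^3.$$
On the other hand, $J\zeta_s/\zeta=2k_0b^2+O(L\zeta^3)$. So the terms $2k_0b^2$ cancel, and \eqref{dJ} yields
$$\Big(\frac J\zeta\Big)_s\ge-C\zeta^{11/10}-C\beta^{-1/10}\omega(1+\cD^{1/2})\zeta^{-1}.$$
We integrate, using \eqref{intz}, \eqref{intD} and \eqref{Jb}:
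$$-\frac b\zeta\ge1-C\eta_1^{1/10}-C\beta^{9/10}\ge\frac34.$$
This closes the bootstrap, and $\zeta$ reaches $\eta_1$ at a finite time $s_4$.

\medskip\noindent{\bf Step 5. Conclusion.}
We have $\lambda_t=(a_\lambda-b)/\lambda$ and $x_t=a_x/\lambda$. So part (2) follows from \eqref{boot2} and \eqref{sizes2}.

On $[s_0,s_2]$, \eqref{short} follows from \eqref{intl} and \eqref{prep}. On $[s_2,s_4]$, it follows from the bounds $s_4-s_2\lesssim\beta^{-1}$, $\lambda\lesssim\lambda_2/\beta\le\beta^5\lambda_1$ and $\omega\lesssim\beta^3$. This proves (1).

For (3), recall that $\ell\sim\beta/\lambda_2$. Suppose first that $m>0$. In phase (I),
$$(\log\lambda+1/b)_s\le-b/2+Cb^{K-3}<0,$$
so $\lambda_1\le e^{-1/b_1}$. Also $\lambda_1^m=\gamma b_1^{-K}\ge\gamma$. Thus $b_1\ge m/|\log\gamma|$. Since $\eta\beta^3\ge b_1^K$, we get $\beta=\gamma^{o(1)}$. The claim now follows from $\lambda_2^m=\gamma/(\eta\beta^3)$.

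Suppose now that $m=0$. Then $b_1=\gamma^{1/K}$ and $\beta\sim\gamma^{1/3}$. In phase (II), \eqref{sizes} and \eqref{rates} give $|(b^3)_s|\lesssim\gamma|\lambda_s/\lambda|$. Hence $\log(\lambda_1/\lambda_2)\gtrsim\gamma^{-1+3/K}$. Conversely, \eqref{mass} gives $\gamma(s_2-s_0)\lesssim1$, so that
\[
\log(1/\lambda_2)\le\log(1/\lambda_0)+(s_2-s_0)\lesssim\gamma^{-1}.\qedhere
\]
\end{proof}

\section{Continuation after the blow-up time}

We now prove Theorem \ref{MT}. In Steps 1--4 we work along a subsequence given by Proposition \ref{Pdyn}, and extract further subsequences when needed. Constants may now depend on $\eta_1$.

\medskip\noindent{\bf Step 1. The residue is unchanged on $[t_0,t_4]$.}
We have $dt=\lambda^2ds$ and $|x_s|\lesssim\lambda$. So \eqref{short} gives $t_4\to T$ and $x_4\to x^*$. Since $w$ is bounded in $H^1$,
$$\|f(u_\gamma)\|_{L^1}+\gamma\|g_1(u_\gamma)\|_{L^1}\lesssim(1+\omega)\lambda^{\frac d2-2}.$$
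Hence, for $\phi\in C_c^\infty$ and $t\in[t_0,t_4]$, the equation gives
$$|(u_\gamma(t)-u_\gamma(t_0),\phi)|\lesssim_\phi(t_4-t_0)+\int_{s_0}^{s_4}\lambda^{d/2}ds\to0.$$
Therefore
\begin{equation}\label{weak}
u_\gamma(t)\rightharpoonup u^*\quad\text{in }L^2,\ \text{uniformly for }t\in[t_0,t_4].
\end{equation}

\medskip\noindent{\bf Step 2. Identification of the outgoing bubble.}
The function
$$W_\gamma(\tau,y)=\lambda_4^{d/2}u_\gamma(t_4+\lambda_4^2\tau,\,x_4+\lambda_4y)$$
solves (NLS$_{\omega_4}$), and $\omega_4\to0$. Its scale and center are $\hat\lambda=\lambda/\lambda_4$ and $\hat x=(x-x_4)/\lambda_4$. Let $\tau_3=(t_3-t_4)/\lambda_4^2$. By Proposition \ref{Pdyn}(2), $\hat\lambda(\tau_3)\to0$, and on $[\tau_3,0]$ we have $\hat\lambda_\tau\sim1$ and $|\hat x_\tau|\lesssim\hat\lambda$.

After extraction, $\tau_3\to\tau_*\in(-\infty,0)$, and $\hat\lambda$, $\hat x$ converge locally uniformly on $(\tau_*,0]$. For some $y_*\in\R^d$, their limits satisfy
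\begin{equation}\label{limpar}
\hat\lambda_\infty(\tau)\sim\tau-\tau_*,\qquad|\hat x_\infty(\tau)-y_*|\lesssim(\tau-\tau_*)^2.
\end{equation}
On compact subintervals of $(\tau_*,0]$, $W_\gamma$ is bounded in $H^1$ and $\partial_\tau W_\gamma$ is bounded in $H^{-1}$. So we may assume that $W_\gamma$ converges in $L^2_{\rm loc}$ and weakly in $H^1$, locally uniformly in time. The limit $W\in L^\infty_{\rm loc}((\tau_*,0],H^1)$ solves \eqref{NLS}. By uniqueness it is a strong $H^1$ solution.

Since $\mu_4\le0$ and $A_4\to\infty$, we have $M(W)\le M(Q)$. By the last bound in \eqref{expand},
\begin{equation}\label{conc}
\hat\lambda_\infty^{d/2}\,\big|W(\tau,\hat x_\infty+\hat\lambda_\infty\,\cdot)\big|\to Q\quad\text{in }L^2_{\rm loc},\quad\text{as }\tau\downarrow\tau_*.
\end{equation}
Thus $W$ blows up at $\tau_*$. Hence $M(W)=M(Q)$, and Theorem \ref{TM} applies. The center of $|W(\tau)|$ is then an affine function of $\tau$. By \eqref{limpar} and \eqref{conc}, it equals $y_*+o(\tau-\tau_*)$. So there is no Galilean boost, and
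$$W(\tau,y)=e^{i\theta_*}S_{\ell_*}(\tau-\tau_*,y-y_*)\qquad\text{for some }\ell_*>0,\ \theta_*\in\R.$$
This formula extends $W$ to all $\tau>\tau_*$, with $W\in L^p([0,\infty)\times\R^d)$. In the original variables, $W$ becomes
$$B_\gamma(t,x)=e^{i\theta_*}S_{\ell_\gamma}(t-T_\gamma,x-x_\gamma),$$
where
$$\ell_\gamma=\ell_*/\lambda_4\sim\ell,\qquad T_\gamma=t_4+\lambda_4^2\tau_*\to T,\qquad x_\gamma=x_4+\lambda_4y_*\to x^*.$$

We have $(u_\gamma(t_4),B_\gamma(t_4))\to M(Q)$ and $(u^*,B_\gamma(t_4))\to0$. Together with \eqref{weak}, this gives
$$\|u_\gamma(t_4)-u^*-B_\gamma(t_4)\|_{L^2}^2=M(u_\gamma(t_4))-M(u^*)-M(Q)+o(1).$$
But $M(u_\gamma(t_4))\le M(u_0)=M(u^*)+M(Q)$. We conclude that
\begin{equation}\label{strong}
\|u_\gamma(t_4)-v(t_4)-B_\gamma(t_4)\|_{L^2}\to0,\qquad\int_0^{t_4}\!\!\int\mathfrak d_\gamma\to0.
\end{equation}

\medskip\noindent{\bf Step 3. Perturbation theory after $t_4$.}
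For $z\in\{v,B_\gamma\}$ and $t\ge t_4$, define
$$\tilde z(t)=\cT_\gamma\big[z(t_4),f(z(t_4+\cdot))\big](t-t_4).$$
In case (A), $\tilde v=v$ and $\tilde B_\gamma=B_\gamma$. In case (V) we apply Lemma \ref{Llin} twice: to $v(t_4+\cdot)$, whose data and source converge as $t_4\to T$, and after rescaling to the fixed function $W$. With space-time norms taken on $[t_4,\infty)\times\R^d$ and $t_5=t_4+\lambda_4^2\gamma^{-2}$, this gives
\begin{equation}\label{tilde}
\begin{gathered}
\|\tilde v-v\|_{L^p}+\|\tilde B_\gamma-B_\gamma\|_{L^p}\to0,\\
\sup_{[t_4,T_0]}\|\tilde v-v\|_{L^2}+\sup_{t\ge t_5}\|\tilde B_\gamma(t)\|_{L^2}\to0.
\end{gathered}
\end{equation}

The $L^p$ norm of $v$ on $[t_4,t_4+\lambda_4]\times\R^d$ tends to zero. So does the $L^p$ norm of $B_\gamma$ on $[t_4+\lambda_4,\infty)\times\R^d$. Hence, in both cases,
$$\|f(\tilde v+\tilde B_\gamma)-f(v)-f(B_\gamma)\|_{L^{p'}}\to0.$$
We now rescale by $\lambda_4$ and apply Lemma \ref{Lpert} to $z=W_\gamma$, with $\tilde z$ the rescaling of $\tilde v+\tilde B_\gamma$. The hypotheses hold by \eqref{strong}, since $W_\gamma(0)$ is bounded in $H^1$ and $\omega_4\to0$. We obtain
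\begin{equation}\label{final}
\sup_{t\ge t_4}\|u_\gamma(t)-\tilde v(t)-\tilde B_\gamma(t)\|_{L^2}\to0,\qquad\|W_\gamma\|_{X^1([0,\infty))}\lesssim1.
\end{equation}

\medskip\noindent{\bf Step 4. Proof of the three assertions along the subsequence.}

\emph{Assertion (2).} In case (A), \eqref{final} gives \eqref{eject}. It also gives
$$\int_{t_4}^\infty\!\!\int\mathfrak d_\gamma=2\omega_4\int_0^\infty\!\!\int|W_\gamma|^{q+1}\lesssim\omega_4\to0.$$
With \eqref{strong}, the total dissipation tends to zero. We return to \eqref{speed} in Step 5.

\emph{Assertion (3).} In case (V), Proposition \ref{Pdyn}(3) gives $\lambda_4\le\exp(-\gamma^{-1/2})$. Hence $(t_5-t_4)/\gamma\to0$. By \eqref{tilde} and \eqref{final},
$$\sup_{[t_5,T_0]}\|u_\gamma-v\|_{L^2}\to0.$$
By \eqref{mass} and \eqref{strong}, the dissipation on $[0,t_4]\cup[t_5,T_0]$ tends to $0$, and the dissipation on $[t_4,t_5]$ tends to $M(Q)$. To locate it in space, let $\phi\in C_c^\infty(\R^d)$ be real. Then
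$$\frac d{dt}\int\phi|u_\gamma|^2=2\int\nabla\phi\cdot j(u_\gamma)+\gamma\int\Delta\phi\,|u_\gamma|^2-\int\phi\,\mathfrak d_\gamma.$$
By \eqref{mass}, $\int_{t_4}^{t_5}\|\nabla u_\gamma\|_{L^2}\,dt\lesssim((t_5-t_4)/\gamma)^{1/2}\to0$. Therefore, using \eqref{strong},
$$\int_{t_4}^{t_5}\!\!\int\phi\,\mathfrak d_\gamma=\int\phi\big(|u_\gamma(t_4)|^2-|u_\gamma(t_5)|^2\big)+o(1)\to M(Q)\phi(x^*).$$
Since the total mass of these positive measures also tends to $M(Q)$, \eqref{anomaly} follows.

\emph{Assertion (1).} In case (V), the strong convergence has just been proved. In case (A), the strong local convergence follows from \eqref{eject}, since $\sup_{t\ge T_1}\|B_\gamma(t)\|_{L^\infty}\to0$.

For the weak convergence, let $\phi\in C_c^\infty$. We have $\|U_\gamma(t)^*\phi\|_{L^\infty}\lesssim\|\hat\phi\|_{L^1}$. So for $t\in[t_4,T_0]$,
$$|(\tilde B_\gamma(t),\phi)|\lesssim_\phi\|B_\gamma(t_4)\|_{L^1}+\int_{t_4}^{T_0}\|f(B_\gamma)\|_{L^1}\,dt\lesssim_{T_0}\lambda_4^{d/2}|\log\lambda_4|\to0.$$
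Hence $u_\gamma-v\rightharpoonup0$ uniformly on $[t_4,T_0]$. The interval $[0,t_0]$ is covered by Proposition \ref{Pdyn}(1), and the interval $[t_0,t_4]$ by \eqref{weak}. Both $u_{\rm ext}$ and $v$ are weakly continuous at $T$, with value $u^*$. So $u_\gamma\rightharpoonup u_{\rm ext}$ uniformly on $[0,T_0]$.

Finally, $\|f(u(t))\|_{L^1}\lesssim\|\nabla u(t)\|_{L^2}^{2-d/2}$ is integrable on $[0,T)$ by \eqref{loglog}, and $f(v)\in L^{p'}_{t,x}$. Thus $f(u_{\rm ext})$ is locally integrable. The function $u_{\rm ext}$ solves \eqref{NLS} on each side of $T$ and is weakly continuous at $T$. So it is a solution in the sense of distributions.

\medskip\noindent{\bf Step 5. Removal of the subsequence.}
Assertions (1) and (3), and the first claim in (2), concern limits which do not depend on the subsequence. They therefore hold as $\gamma\to0$.

For the rest of (2), consider the sum of the following five quantities:
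\begin{itemize}
\item $|t'-T|$, $|T_\gamma-T|$ and $|x_\gamma-x^*|$;
\item the supremum in \eqref{eject}, taken over $t\ge t'$;
\item the absolute value of the term $o(1)$ in \eqref{speed}.
\end{itemize}
Let $\delta(\gamma)$ be the infimum of this sum over all $t'>T_\gamma$, $x_\gamma$, $\theta_\gamma$ and $\ell_\gamma>1$. By Steps 2 and 3 with $t'=t_4$, and by Proposition \ref{Pdyn}(3), every sequence $\gamma\to0$ has a subsequence along which $\limsup\delta(\gamma)\le3/K$. The integer $K$ can be taken arbitrarily large, since $\alpha^*$ does not depend on it. Hence $\delta(\gamma)\to0$. Choosing almost minimizing parameters gives \eqref{eject} and \eqref{speed}. The proof of Theorem \ref{MT} is complete.\qed

\begin{thebibliography}{99}

\bibitem{ACS} P. Antonelli, R. Carles and C. Sparber, \emph{On nonlinear Schr\"odinger-type equations with nonlinear damping}, Int. Math. Res. Not. (2015), 740--762.

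\bibitem{B} V. Banica, \emph{Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004), 139--170.

\bibitem{BJ} P. Bechouche and A. J\"ungel, \emph{Inviscid limits of the complex Ginzburg--Landau equation}, Comm. Math. Phys. 214 (2000), 201--226.

\bibitem{C} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{Da} M. Darwich, \emph{On the $L^2$-critical nonlinear Schr\"odinger equation with a nonlinear damping}, Commun. Pure Appl. Anal. 13 (2014), 2377--2394.

\bibitem{DNPZ} S. Dyachenko, A. C. Newell, A. Pushkarev and V. E. Zakharov, \emph{Optical turbulence: weak turbulence, condensates and collapsing filaments in the nonlinear Schr\"odinger equation}, Phys. D 57 (1992), 96--160.

\bibitem{EM} J. M. Escorcia and A. A. Mailybaev, \emph{Post-blowup dynamics for the nonlinear Schr\"odinger equation}, arXiv:2301.11736.

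\bibitem{F} G. Fibich, \emph{Self-focusing in the damped nonlinear Schr\"odinger equation}, SIAM J. Appl. Math. 61 (2001), 1680--1705.

\bibitem{FK1} G. Fibich and M. Klein, \emph{Continuations of the nonlinear Schr\"odinger equation beyond the singularity}, Nonlinearity 24 (2011), 2003--2045.

\bibitem{FK2} G. Fibich and M. Klein, \emph{Nonlinear-damping continuation of the nonlinear Schr\"odinger equation -- a numerical study}, Phys. D 241 (2012), 519--527.

\bibitem{FMR} G. Fibich, F. Merle and P. Rapha\"el, \emph{Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schr\"odinger equation}, Phys. D 220 (2006), 1--13.

\bibitem{L} Y. Lan, \emph{On continuation properties after blow-up time for $L^2$-critical gKdV equations}, arXiv:1709.09535.

\bibitem{M1} F. Merle, \emph{On uniqueness and continuation properties after blow-up time of self-similar solutions of nonlinear Schr\"odinger equation with critical exponent and critical mass}, Comm. Pure Appl. Math. 45 (1992), 203--254.

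\bibitem{M2} F. Merle, \emph{Limit behavior of saturated approximations of nonlinear Schr\"odinger equation}, Comm. Math. Phys. 149 (1992), 377--414.

\bibitem{M3} F. Merle, \emph{Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power}, Duke Math. J. 69 (1993), 427--454.

\bibitem{MR1} F. Merle and P. Rapha\"el, \emph{The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation}, Ann. of Math. 161 (2005), 157--222.

\bibitem{MR2} F. Merle and P. Rapha\"el, \emph{Sharp upper bound on the blow-up rate for the critical nonlinear Schr\"odinger equation}, Geom. Funct. Anal. 13 (2003), 591--642.

\bibitem{MR3} F. Merle and P. Rapha\"el, \emph{On universality of blow-up profile for $L^2$ critical nonlinear Schr\"odinger equation}, Invent. Math. 156 (2004), 565--672.

\bibitem{MR4} F. Merle and P. Rapha\"el, \emph{On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. 19 (2006), 37--90.

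\bibitem{MR5} F. Merle and P. Rapha\"el, \emph{Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation}, Comm. Math. Phys. 253 (2005), 675--704.

\bibitem{MRS} F. Merle, P. Rapha\"el and J. Szeftel, \emph{The instability of Bourgain--Wang solutions for the $L^2$ critical NLS}, Amer. J. Math. 135 (2013), 967--1017.

\bibitem{R} P. Rapha\"el, \emph{Stability of the log-log bound for blow up solutions to the critical non linear Schr\"odinger equation}, Math. Ann. 331 (2005), 577--609.

\bibitem{RS} P. Rapha\"el and J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011), 471--546.

\bibitem{Ru} W. Ruffenach, \emph{Wave collapse proliferation as a mechanism for anomalous dissipation and spontaneous stochasticity}, arXiv:2607.18788.

\bibitem{T} T. Tao, \emph{Global existence and uniqueness results for weak solutions of the focusing mass-critical nonlinear Schr\"odinger equation}, Anal. PDE 2 (2009), 61--81.

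\bibitem{W1} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983), 567--576.

\bibitem{W2} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985), 472--491.

\bibitem{YRZ} K. Yang, S. Roudenko and Y. Zhao, \emph{Blow-up dynamics and spectral property in the $L^2$-critical nonlinear Schr\"odinger equation in high dimensions}, arXiv:1712.07647.

\end{thebibliography}

\end{document}
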